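\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newenvironment{pf}{\par\noindent{\it Proof:}\ }{\hfill$\Box$\par\medskip}

\def\ov#1{\overline{#1}}
\def\wh#1{\widehat{#1}}
\def\ti#1{\tilde{#1}}
\def\P{\mathbb P}
\def\Pn{\P^n}
\def\Z{\mathbb Z}
\def\bA{\mathbb A}
\def\bF{\mathbb F}
\def\kk{\Bbbk}
\def\O{\mathcal O}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\M{\mathfrak M}
\def\D{\mathfrak D}
\def\m{\mathfrak m}
\def\fb{\mathfrak b}
\def\sH{\mathsf H}
\def\al{\alpha}
\def\be{\beta}
\def\ep{\epsilon}
\def\la{\lambda}
\def\ze{\zeta}
\def\vph{\varphi}
\def\Ga{\Gamma}
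\def\La{\Lambda}
\def\Si{\Sigma}
\def\lra{\longrightarrow}
\def\Hilb{\textnormal{Hilb}}
\def\id{\textnormal{id}}

\begin{document}

\title{The Singularities of the Main Component of\\
the Hilbert Scheme of Space Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The smooth curves of genus $g$ and degree $d\ge2g-1$ in $\P^3$ form a smooth
irreducible family. We determine which singularities appear on its closure in the
Hilbert scheme as $g$ and $d$ vary. Away from characteristic~$2$ and up to smooth
parameters, every reduced equidimensional singularity defined over the prime field does.
The same holds in $\Pn$ for each $n\ge3$, and for flat singularities over $\Z[1/2]$.
These singularities occur at embedded stable curves. They are therefore shared by the
main component of the moduli space of stable maps, and boundary blowups of the kind
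that desingularize it in genus one leave them unchanged.
As applications, the main component has no desingularization smooth over $\Z$ in large
genus, and a nodal space curve in characteristic~$p$ can be a limit of smooth curves of
characteristic~$0$ without being smoothable in characteristic~$p$.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

\subsection{Background and Applications}
\label{background_subs}

Let $\cH_{g,d}(\Pn)\subset\Hilb(\Pn)$ be the open subscheme parametrizing smooth
connected curves of genus~$g$ and degree~$d$. If $d\ge2g-1$, these curves are nonspecial,
and $\cH_{g,d}(\Pn)$ is smooth and irreducible whenever it is nonempty. Its closure
$\ov\cH_{g,d}^0(\Pn)$ is the {\it main component} of the Hilbert scheme. In the same range,
the closure of the locus of maps with smooth domain is the main component
$\ov\M_{g,k}^0(\Pn,d)$ of the moduli space of stable maps. These are the components
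on which one counts smooth curves. A basic question is whether they are
better behaved than the moduli spaces that contain them.

In low genus they are. Vakil and Zinger~\cite{VZ} desingularized $\ov\M_{1,k}^0(\Pn,d)$
by blowing up boundary strata, and made the sheaves $\pi_*\textnormal{ev}^*\O_{\Pn}(a)$
locally free at the same time. This underlies the computation of the genus-one
Gromov-Witten invariants of Calabi-Yau hypersurfaces in~\cite{Zi}.
The construction was recast through local equations in~\cite{HL1} and through logarithmic
geometry in~\cite{RSW}. It was extended to genus two in \cite{HLN}, \cite{HN},
and~\cite{BC}, and \cite{HN} sets out a program for higher genera.
In every genus, the sheaves can be made locally free by determinantal blowups, which leads to
reduced Gromov-Witten invariants; see \cite{HL2} and~\cite{CMMP}.
Conditions for smoothing maps with contracted components of any genus are given in
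\cite{RS1} and~\cite{RS2}.

The authors of~\cite{VZ} did not expect their theorem to persist in all genera, because
spaces of smooth curves satisfy Murphy's law~\cite{Va}.
However, the singular points produced in~\cite{Va} are special curves.
That theorem says nothing about the main component for $d\ge2g-1$.
In genus one and two, the singular points of this component are
maps that contract or multiply cover a part of the domain, and one might hope that
in every genus it is enough to repair such maps.

We show that this hope fails as strongly as it can, already for space curves.
Being the closure of a smooth family, $\ov\cH_{g,d}^0(\P^3)$ is reduced, equidimensional,
and flat over the base. By Theorem~\ref{main_thm}, away from characteristic~$2$
there is no other restriction on its singularities.
The curves at which these singularities occur are as mild as a singular curve can be:
they are embedded, they are stable in the sense of Deligne and Mumford, and they consist of one smooth
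curve with disjoint smooth tails. The theorem thus applies to every compactification in which
embedded stable curves form an open subset. Besides the Hilbert scheme, these include
the moduli spaces of stable maps and of stable quotients~\cite{MOP}.

There are several consequences for the desingularization problem.
Blowups along monomial ideals in the node-smoothing parameters, which suffice in genus one,
are isomorphisms at our points. If $n\ge4$, so are the determinantal blowups of~\cite{HL2}
for any prescribed finite set of the bundles~$\O_{\Pn}(a)$.
In large genus no desingularization of any kind is smooth over~$\Z$.
In odd characteristic, desingularizing the main components in all genera
would resolve every singularity locally in the smooth topology.
See Corollary~\ref{main_crl} and the paragraph before it.

The proof draws on several earlier ideas. Universality comes from Mn\"ev's
theorem~\cite{Mn}, in the form proved in~\cite{LV} and used in~\cite{Va}.
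Combinations of two coplanar lines on a surface were shown to have non-reduced
Noether-Lefschetz loci in~\cite{Ma}. Such loci were used to produce non-reduced components of
Hilbert schemes in~\cite{Da}; the comparison through flag Hilbert schemes goes back to
Kleppe, see~\cite{Kl}. Killing obstructions by attaching tails is a technique of \cite{HH}
and~\cite{GHS}, and our local equations are modeled on~\cite{HL1}.
Subsection~\ref{tougeron_subs} uses the argument of Tougeron's implicit function
theorem~\cite{To}.

{\it Remark:} The genera we obtain are large, and we prove nothing about any given small genus,
such as~$3$. We do not treat characteristic~$2$.

\subsection{Description of the Singularities}
\label{descr_subs}

Throughout the paper, the base ring $R$ is either $\Z[1/2]$ or a prime field of
characteristic other than~$2$. Moduli spaces and scheme-theoretic closures are formed over~$R$.
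Let $\kk$ be an algebraic closure of the residue field of a maximal ideal of~$R$.
Let $\La$ be the ring of Witt vectors of $\kk$ if $R=\Z[1/2]$, and $\La=\kk$ otherwise.

By an {\it algebra} we mean a complete Noetherian local $\La$-algebra with residue
field~$\kk$. Its maximal ideal is denoted by~$\m$. We write $A\sim A'$ if
$$A[[x_1,\ldots,x_r]]\cong A'[[x_1,\ldots,x_{r'}]]$$
as $\La$-algebras for some $r$ and $r'$. If $Y$ is locally of finite type over $R$ and
$y\in Y(\kk)$, let $\wh\O_{Y,y}$ be the completed local ring of $Y_{\La}$ at~$y$.
By Artin approximation~\cite{Ar}, $\wh\O_{Y,y}\sim\wh\O_{Y',y'}$ implies that some pointed
scheme has smooth morphisms to both $(Y,y)$ and $(Y',y')$. The two points then have
the same singularity type in the sense of~\cite{Va}.
We denote the projection from the universal curve over $\ov\cH_{g,d}^0(\Pn)$ by~$\pi$.

\begin{thm}
\label{main_thm}
Suppose $n\ge3$, $a_0\ge1$, $Y$ is a reduced, equidimensional, flat $R$-scheme of finite type,
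and $y\in Y(\kk)$. There exists $g_0$ such that for all $g\ge g_0$ and $d\ge2g-1$
the main component $\ov\cH_{g,d}^0(\Pn)$ contains a Deligne-Mumford stable curve
$\wh{C}\subset\Pn_{\kk}$ with the following properties.\\
(1) The completed local ring $A$ of $\ov\cH_{g,d}^0(\Pn)$ at $\wh{C}$ satisfies
$A\sim\wh\O_{Y,y}$.\\
(2) There is a non-zero-divisor $\tau\in A$ such that the smoothing parameter of
every node of $\wh{C}$ is $\tau$ times a unit.\\
(3) If $n\ge4$ and $1\le a\le a_0$, then over $A$ the sheaf $\pi_*\O(a)$ is free
and $R^1\pi_*\O(a)$ is a free $A/(\tau)$-module.
\end{thm}

The hypotheses on $Y$ are necessary near $y$, since they hold for the main component and
are local in the smooth topology.
Near $\wh{C}$, the Hilbert scheme coincides with $\ov\M_{g,0}(\Pn,d)$, and marking distinct
smooth points is a smooth operation. Thus, the theorem holds for
$\ov\M_{g,k}^0(\Pn,d)$ as well.
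By~(2), every nonzero monomial ideal in the smoothing parameters is generated by a power of~$\tau$.
By~(3), so is every Fitting ideal of $R^1\pi_*\O(a)$.
Blowing up such ideals has no effect at~$\wh{C}$.

\begin{crl}
\label{main_crl}
Suppose $n\ge3$ and $p$ is an odd prime. The following statements concern $d\ge2g-1$ and hold
for $\ov\cH_{g,d}^0(\Pn)$ and for $\ov\M_{g,k}^0(\Pn,d)$.\\
(1) For large $g$, the main component is neither normal, nor geometrically unibranch,
nor Cohen-Macaulay.\\
(2) If $R=\Z[1/2]$ and $g$ is large, no algebraic stack smooth over $R$ surjects onto
the main component. Moreover, there is a stable curve of genus $g$ and degree $d$ in
$\Pn_{\ov\bF_p}$ which is a limit of smooth curves of characteristic~$0$, but not of
smooth curves of characteristic~$p$.\\
(3) If the main component over $\bF_p$ has a resolution of singularities for pairs $(g,d)$
with $g$ arbitrarily large, then every variety over $\bF_p$ has a smooth cover
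which admits a resolution of singularities.
\end{crl}

Behind Theorem~\ref{main_thm} is a general fact: the boundary of the main component sees
the obstructions of every nodal space curve, on whatever component that curve lies.
If $I$ is an ideal of a ring~$P$, the deformation of $P$ to the normal cone of $I$
is the spectrum of the ring $P[\tau,I/\tau]\subset P[\tau,\tau^{-1}]$.
Its divisor $\tau=0$ is the normal cone; see \cite[Chapter~5]{Fu}.

\begin{thm}
\label{cone_thm}
Suppose $X\subset\P^3_{\kk}$ is a smooth or nodal curve and
$\wh\O_{\Hilb(\P^3),X}=P/I$, where $P$ is a power series ring over~$\La$.
Let $N$ be the completion of $P[\tau,I/\tau]$ at any maximal ideal containing $\m_P$ and~$\tau$.
Then Theorem~\ref{main_thm} holds with $N$ in place of $\wh\O_{Y,y}$.
\end{thm}

In the proof, the elements called $\tau$ in the two theorems correspond to each other.
Thus, up to smooth parameters, the cones that define virtual classes~\cite{BF} on the other
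components reappear as boundary divisors of the main one.

\subsection{Outline of the Main Construction}
\label{outline_subs}

Section~\ref{cone_sec} is commutative algebra. Given $Y$, we find a scheme $Z$ whose
deformation to the normal cone has the singularity of~$Y$ at a general point over a given point of~$Z$.
We then show that this singularity survives if the equations $t_p$ of $Z$ are replaced by
their squares, provided that the linear relations among the $t_p$ determine their signs.

The squares are what the geometry of $\P^3$ provides. In Section~\ref{surface_sec} we encode $Z$
by the incidences between two families $X_+$ and $X_-$ of disjoint lines, and put all
these lines on a smooth surface~$S$ of large degree. We compute the locus of surfaces
to which $\O_S(X_+-X_-)$ extends. Inside a smooth germ, the locus where every line
persists is given by one equation $t_p=0$ for each point $p$ of $X_+\cap X_-$.
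The locus where the line bundle persists is given by the equations $t_p^2=0$.

Section~\ref{tails_sec} proves Theorem~\ref{cone_thm}. We may assume that the curve
is a very ample divisor $C$ on a surface~$S$. Its actual obstructions then lie in a small
subspace $V_S$ of the obstruction space~$V$. We attach $\dim(V/V_S)+1$ tails.
The equations indexed by $V/V_S$ force all node-smoothing parameters to be unit multiples
of a single one,~$\tau$. The equations indexed by $V_S$ change from $G_0=0$ to $G_0=\tau\Upsilon$,
where $\Upsilon$ can be varied freely by tilting the tails along~$S$.
These are the equations of the deformation to the normal cone.
Section~\ref{proof_sec} assembles the three parts.

\section{Deformations to Normal Cones}
\label{cone_sec}

\subsection{Algebras and Presentations}
\label{present_subs}

A {\it presentation} is a pair $(P,I)$, where $P$ is a power series ring over $\La$ and
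$I\subset\m_P$ is an ideal. We put
$$W(P,I)=\textnormal{Hom}_{\kk}(I/\m I,\kk).$$
If $f=(f_1,\ldots,f_r)$ generates $I$ and $w\in\kk^r$, choose a lift $\ti{w}\in\La^r$ and let
\begin{equation}\label{Ndfn_e}
N(f;w)=P[[\tau,u_1,\ldots,u_r]]\big/
\Big(\big(f_i-\tau(\ti{w}_i+u_i)\big)_{i}:\tau^{\infty}\Big).
\end{equation}
The ring $P[\tau,I/\tau]$ is the quotient of $P[\tau,U_1,\ldots,U_r]/(f_i-\tau U_i)_i$
by its $\tau$-power torsion, and saturation commutes with flat base change.
Thus, $N(f;w)$ is the completion of $P[\tau,I/\tau]$ at the ideal
$(\m_P,\tau,f_i/\tau-\ti{w}_i)$. This ideal is either maximal or the unit ideal.

We view $W(P,I)$ as a subspace of $\kk^r$ by evaluating on the~$f_i$.
It is the annihilator of the reductions of the syzygies $\sum\la_if_i=0$.
Since such a syzygy gives $\sum\la_iU_i=0$ in $P[\tau,I/\tau]$,
\begin{equation}\label{Nzero_e}
N(f;w)=0\qquad\hbox{if}\quad w\not\in W(P,I).
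\end{equation}
If $w\in W(P,I)$, then $N(f;w)$ does not depend on the choice of generators.

\begin{dfn}
\label{occur_dfn}
An algebra $N$ {\tt occurs over} $P/I$ if $N\sim N(f;w)$ for some $w\in W(P,I)$.
It {\tt occurs generically} if this holds for all $w$ in a dense open subset of $W(P,I)$.
\end{dfn}

\begin{lmm}
\label{invariance_lmm}
Both properties in Definition~\ref{occur_dfn} depend only on the $\sim$-class of $P/I$.
\end{lmm}

\begin{pf}
Replacing $(P,I)$ by $(P[[x]],IP[[x]])$ leaves $W$ unchanged and adds a variable to
each $N(f;w)$. Replacing it by $(P[[x]],(I,x))$ replaces $W$ by $W\times\kk$, and
eliminating $x$ from~\eqref{Ndfn_e} gives
$$N\big((f,x);(w,w')\big)=N(f;w)[[u']].$$
Both properties are therefore invariant under these two moves.
Suppose $P/I\cong P'/I'$ and $P'=\La[[x_1,\ldots,x_r]]$.
The kernel of the surjection $P\,\wh\otimes_{\La}P'\lra P/I$ is $(I,x_j-h_j)_j$ for some
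$h_j\in\m_P$. This presentation is thus obtained from $(P,I)$ by moves of the second kind.
By symmetry, it is also obtained from $(P',I')$ in this way.
\end{pf}

\subsection{Realizing a Reduced Singularity}
\label{tougeron_subs}

\begin{prp}
\label{tougeron_prp}
If $(Y,y)$ is as in Theorem~\ref{main_thm}, there exist an $R$-scheme $Z$ of finite type
and $z\in Z(\kk)$ such that $\wh\O_{Y,y}$ occurs generically over $\wh\O_{Z,z}$.
\end{prp}

\begin{pf}
Replace $Y$ by an affine neighborhood of $(y,0)$ in $Y\times\bA^1$. Then $y$ is not a generic
point, and $Y\subset\bA^r_R$ is defined by an ideal $J\subset R[x]$ of pure codimension~$c$.
Since $Y$ is reduced and flat and the fraction field of $R$ is perfect, $Y$ is smooth
over~$R$ at its generic points. Choose $F=(F_1,\ldots,F_c)\in J^c$ generating $J$ at all
of these points. No minimal prime of $J$ contains the ideal $(F):J$, the ideal of
$c\times c$ minors of the Jacobian matrix~$DF$, or the maximal ideal of~$y$.
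By prime avoidance, the product of these three ideals has an element $h$ lying in no minimal
prime of~$J$. Then $h(y)=0$,
\begin{equation}\label{Fh_e}
(F):h^{\infty}=J,\qquad\hbox{and}\qquad DF\cdot\Theta=h\cdot\id_c
\end{equation}
for some $r\times c$ matrix $\Theta$ of polynomials; the last identity follows from Cramer's rule.

Let $Z$ be defined by $(h^3,F)$, $z=y$, $P=\wh\O_{\bA^r,y}$, and $I=(h^3,F)P$.
If $h^3$ were in $\m I$, it would be in $JP$, whereas $h$ is a non-zero-divisor
modulo~$JP$. Thus, the condition $w(h^3)\neq0$ defines a dense open subset of $W(P,I)$.
For $w$ in this subset, the equation $h^3=\tau(\ti{w}_0+u_0)$ eliminates~$\tau$, and
$$N\big((h^3,F);w\big)=P'\big/\big((F-h^3\xi):h^{\infty}\big),\qquad
P'=P[[u_0,\ldots,u_c]],\quad \xi_i=\frac{\ti{w}_i+u_i}{\ti{w}_0+u_0}.$$
By Taylor's formula and~\eqref{Fh_e}, for $v\in P'^c$
$$F(x+h^2\Theta v)=F(x)+h^3v+h^4\Psi(v),$$
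where $\Psi$ is a polynomial map with coefficients in~$P$.
Since $h\in\m$, the equation $v=-\xi-h\Psi(v)$ can be solved by iteration.
For this~$v$, the substitution $x\mapsto x+h^2\Theta v$ fixing the $u_i$ is an automorphism of $P'$,
because $h^2\in\m^2$. It takes $F$ to $F-h^3\xi$ and $h$ to $h$ times a unit. Therefore,
$$N\big((h^3,F);w\big)\cong P'\big/\big((F):h^{\infty}\big)=\wh\O_{Y,y}[[u_0,\ldots,u_c]].$$
\end{pf}

\subsection{Squaring the Equations}
\label{squares_subs}

A {\it sign change} of $\kk^r$ is a diagonal matrix with entries $\pm1$.
It is {\it nontrivial} if it is not $\pm\id$.

\begin{lmm}
\label{squares_lmm}
Suppose $r\ge2$, $(P,I)$ is a presentation with $I=(t_1,\ldots,t_r)$, and no nontrivial
sign change preserves $W(P,I)\subset\kk^r$. If $N$ occurs generically over $P/I$,
then $N$ occurs over $P/(t_1^2,\ldots,t_r^2)$.
\end{lmm}

\begin{pf}
A general $w\in W(P,I)$ satisfies $N(t;w)\sim N$ and $\ep w\not\in W(P,I)$ for every
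nontrivial sign change~$\ep$. In particular, all $w_i$ are nonzero.
We show that $N(t^2;w^2)\cong N(t;w)$, where the squares are taken entrywise.

Put $v_i=\ti{w}_i+u_i$. Since $2w_i\neq0$, the elements $v_i^2-\ti{w}_i^2$ form another system
of variables for $\La[[u]]$. Thus, $N(t^2;w^2)$ is the image of
$$A=P[[\tau,u]]\big/(t_i^2-\tau v_i^2)_i$$
in $A[1/\tau]$. Let $\theta_i=t_i/v_i$ and $\theta=\theta_1$.
Then $\tau=\theta^2$ and $A=P[[u]]/(\theta_i^2-\theta^2)_i$.
The elements $(1\pm\theta_i/\theta)/2$ of $A[1/\theta]$ are idempotents, and so
$$A[1/\theta]=\prod_{\ep_1=1}A_{\ep}[1/\theta],\qquad\hbox{where}\quad
A_{\ep}=A\big/(\theta_i-\ep_i\theta)_i=P[[\theta,u]]\big/(t_i-\theta\,\ep_iv_i)_i.$$
The image of $A_{\ep}$ in $A_{\ep}[1/\theta]$ is $N(t;\ep w)$.
By~\eqref{Nzero_e}, it is zero unless $\ep=\id$.
Therefore $A[1/\theta]=A_{\id}[1/\theta]$, and the image of $A$ in this ring is $N(t;w)$.
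\end{pf}

\section{Line Bundles on Surfaces in $\P^3$}
\label{surface_sec}

\subsection{Surfaces and Curves}
\label{NL_subs}

Let $S\subset\P^3_{\kk}$ be a smooth surface of degree~$s$, and let $B$ be the completed local ring
at $S$ of the projective space of all surfaces of degree~$s$.
Since $H^1(S,\O_S)=0$, the relative Picard scheme of the universal smooth surface is unramified.
Its completed local ring at a line bundle $L$ on $S$ is thus a quotient
$$A(S,L)=B/I_L.$$
If $B\lra A$ is a homomorphism to an Artinian algebra, $L$ extends to the corresponding
surface $S_A$ if and only if $I_L$ maps to zero, and the extension is then unique up to isomorphism.
Twisting $L$ by $\O_S(1)$ does not change~$I_L$.

\begin{lmm}
\label{flag_lmm}
If $X\subset S$ is an effective divisor with $H^1(\P^3,\cI_X(s))=0$ and $H^1(S,\O_S(X))=0$, then
$$\wh\O_{\Hilb(\P^3),X}\sim A\big(S,\O_S(X)\big).$$
\end{lmm}

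\begin{pf}
It is enough to show that the functor of deformations $X_A\subset S_A\subset\P^3_A$ of the pair
is smooth over both sides. Every section of $\O_X(s)$ comes from $\P^3$, so it extends to
every deformation~$X_A$. By cohomology and base change, $H^0(X_A,\O(s))$ is free and commutes
with base change. The same is then true for the kernel of the surjection
$H^0(\P^3_A,\O(s))\lra H^0(X_A,\O(s))$. This gives smoothness over the Hilbert scheme.
On the other hand, a pair is a surface $S_A$ to which $\O_S(X)$ extends, together with a lift,
up to scaling, of the section defining~$X$. Sections lift because $H^1(S,\O_S(X))=0$.
\end{pf}

We use this lemma in two situations. First, it applies to every $X\in|L(m)|$ if $m$ is large,
by Serre vanishing and duality. Second, a smooth or nodal curve $X\subset\P^3$ lies on smooth
surfaces $S$ of all large degrees~\cite{AK}. The lemma applies to these for large~$s$,
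because $H^1(S,\O_S(X))$ is dual to $H^1(\P^3,\cI_X(s-4))$.
The rest of this section proves the following.

\begin{prp}
\label{surface_prp}
If $Z$ is an $R$-scheme of finite type and $z\in Z(\kk)$, there exist $S$ and $L$ as above
and a presentation $(P,I)$ with $I=(t_1,\ldots,t_r)$ and $r\ge2$ such that
$$P/I\sim\wh\O_{Z,z},\qquad A(S,L)=P/(t_1^2,\ldots,t_r^2),$$
and no nontrivial sign change preserves $W(P,I)\subset\kk^r$.
\end{prp}

\subsection{Initial Data}
\label{config_subs}

A {\it configuration} is a curve $X=X_+\cup X_-$ in $\P^3_{\kk}$, where each of $X_+$ and $X_-$
is a disjoint union of lines and no line belongs to both. Let $E=X_+\cap X_-$ be its set of nodes.
The lines of $X$ define a point in a product of Grassmannians, with tangent space~$T$.
For $p\in E$, let $g_p$ be a local equation of the smooth divisor on which the two lines through
$p$ continue to meet. The {\it incidence algebra} of $X$ is the completed local ring of
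$\{g_p=0:p\in E\}$. We write $dg:T\lra\kk^E$ for the differential of~$(g_p)$.

\begin{lmm}
\label{config_lmm}
Given $(Z,z)$, there exist a configuration $X$ and a nonempty collection of subconfigurations
$K\subset X$, called blocks, such that\\
${}\quad$ ($I1$) the incidence algebra of $X$ is $\sim\wh\O_{Z,z}$;\\
${}\quad$ ($I2$) the incidence algebra of each block is a power series ring over $\La$;\\
${}\quad$ ($I3$) the differentials $dg_p$ at the nodes $p$ of a block $K$ satisfy a unique
linear relation $\eta_K$ up to scaling, and all of its coefficients are nonzero;\\
${}\quad$ ($I4$) every node of $X$ is a node of some block, and one node is common to all blocks.
\end{lmm}

\begin{pf}
By the Mn\"ev-Sturmfels theorem for schemes \cite{LV}, there are finitely many distinct points and
distinct lines in $\P^2_{\kk}$, each line containing at least three of the points, whose
algebra of incidence-preserving deformations is $\sim\wh\O_{Z,z}$.
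The theorem is stated over $\Z$ and with four of the points fixed. We base change to $\La$ and
release these points, which adds the smooth factor~$\textnormal{PGL}_3$.
We may assume that there is at least one line and that every point lies on a line.
Choose affine coordinates $(a,b)$ in which all the points are finite and no two of them have the
same $a$ or the same~$b$. Every line then has an equation $b=\mu a+\nu$ with $\mu\neq0$.

Write $\P^3=\P(\kk^2\oplus\kk^2)$, and let $\ell_1,\ell_2\cong\P^1$ be the lines given by the
summands. A line meeting both of them is the join $m(a,b)$ of unique points $a\in\ell_1$
and $b\in\ell_2$. A line disjoint from both is the graph of a matrix in $\textnormal{GL}_2$.
It meets $m(a,b)$ if and only if this matrix takes $a$ to~$b$.
These statements hold for deformations over Artinian algebras as well.
Let $X_-$ consist of $m(\infty,\infty)$ and of the lines $m(a,b)$ for the given points.
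Let $X_+$ consist of $\ell_1$, $\ell_2$, and, for each given line, the graphs of two matrices
\begin{equation}\label{graph_e}
c\begin{pmatrix}\mu&\nu\\0&1\end{pmatrix}
\end{equation}
with general $c\in\kk^*$. The lines of $X_-$ are disjoint by the choice of coordinates.
The lines of $X_+$ are disjoint because the difference of any two of the matrices is invertible.

The triple $(\ell_1,\ell_2,m(\infty,\infty))$ moves in a smooth $10$-dimensional orbit of
$\textnormal{PGL}_4$. Once this triple is fixed, an incidence-preserving deformation consists of
points $(a,b)$ and matrices of the form~\eqref{graph_e}, subject to $b=\mu a+\nu$ for each incidence
in the plane. Two matrices belonging to the same line keep the same $(\mu,\nu)$, since two points
determine a line. The scalars $c$ are free. This proves~($I1$).

A block consists of $\ell_1$, $\ell_2$, the two graphs belonging to one line of the plane,
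$m(\infty,\infty)$, and the lines $m(a,b)$ for three of the given points on that line.
Then ($I4$) holds. By the previous paragraph, the incidence algebra of a block is smooth of relative
dimension $10+5+2=17$, which gives~($I2$). A block has $16$ nodes and its $8$ lines depend on $32$
parameters, so the relation $\eta_K$ exists and is unique.
If we omit the incidence between the second graph and the third line $m(a,b)$, the same computation
again gives a smooth germ of relative dimension~$17$. Thus, the other $15$ differentials are
independent, and the coefficient of $\eta_K$ at the omitted node is nonzero.
Any two of the four lines of the block in $X_+$ can serve as $\ell_1$ and $\ell_2$, and any
of the four in $X_-$ as $m(\infty,\infty)$. The argument therefore applies to every node.
\end{pf}

We fix such an $X$ and an integer $s\ge4$ so large that no line of $X$ contains more than $s-3$ nodes,
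a general surface of degree $s$ through $X$ is smooth, and the maps
\begin{equation}\label{surj_e}
H^0\big(\P^3,\O(j)\big)\lra H^0\big(X,\O(j)\big),\qquad
H^0\big(\P^3,\cI_X(j)\big)\lra\bigoplus_{p\in E}\cI_X(j)/\m_p\cI_X(j)
\end{equation}
are surjective for $j=s-4$ and $j=s$. Let $S=\{F=0\}$ be a smooth surface of degree $s$
containing~$X$ and
$$L=\O_S(X_+-X_-).$$
Choose a finite set $\Si\subset X$ which contains $E$ and has exactly $s-3$ points on each line.
Let $U=S-\Si$. For a line $\ell\subset X$, put $\Si_{\ell}=\Si\cap\ell$.
The normal bundle $\cN_{\ell/S}$ has degree $2-s$, so
\begin{equation}\label{acyclic_e}
H^0\big(\ell,\cN_{\ell/S}(\Si_{\ell})\big)=H^1\big(\ell,\cN_{\ell/S}(\Si_{\ell})\big)=0.
\end{equation}
Fix an affine chart of $\P^3$ containing~$E$. For each $p\in E$, choose affine coordinates
$(x,y,z)$ on it, centered at $p$ and independent of~$F$, such that the lines of $X_+$ and $X_-$
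through $p$ are the $x$-axis and the $y$-axis, respectively. Then
\begin{equation}\label{alphabeta_e}
F\equiv\al_pz+\be_pxy \pmod{\m_p\cI_X},\qquad \al_p\neq0.
\end{equation}
The restrictions $x_p,y_p$ of $x,y$ are local coordinates on $S$ at~$p$.
At every other $p\in\Si$, choose local coordinates $x_p,y_p$ on $S$ with the same convention:
the line through $p$ is $\{y_p=0\}$ if it lies in $X_+$, and $\{x_p=0\}$ if it lies in~$X_-$.

\subsection{Inductive Construction}
\label{induct_subs}

The lines of $X$ do not deform along with $S$, but they do after the points of $\Si$ are removed.
We now choose these deformations so that they have a simple form near~$\Si$.
Let $S_j$ be the universal surface over $B/\m^j$, and $U_j\subset S_j$ the open subscheme
supported on~$U$.

\begin{lmm}
\label{normalform_lmm}
There exist elements $t_p^{\pm}\in\m_B$ for $p\in\Si$, with $t_p^{\pm}=0$ if $p\not\in X_{\pm}$,
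and, compatibly for all~$j$,\\
${}\quad$ (i) relative Cartier divisors $\cL_{\ell}\subset U_j$ deforming $\ell\cap U$, for all lines
$\ell\subset X$,\\
${}\quad$ (ii) lifts of $x_p$ and $y_p$ to $\O_{S_j,p}$, for all $p\in\Si$,\\
such that for all $\ell\subset X_{\pm}$ and $p\in\Si_{\ell}$ the divisor $\cL_{\ell}$ is given by
$x_py_p=t_p^{\pm}$ at the generic point of~$\ell$.
\end{lmm}

\begin{pf}
Suppose the data are given over $B/\m^j$, and let $J=\m^j/\m^{j+1}$. Lift them arbitrarily;
$\cL_{\ell}$ lifts because $\ell\cap U$ is affine.
At the generic point of~$\ell$, the two lifts $\cL_{\ell}$ and $\{x_py_p=t_p^{\pm}\}$ differ by
a rational section $\delta_{p,\ell}$ of $\cN_{\ell/S}\otimes J$.
We are free to change $\cL_{\ell}$ by any section that is regular on $\ell-\Si_{\ell}$.
By~\eqref{acyclic_e}, we can thus arrange that $\delta_{p,\ell}$ has at most a simple pole at $p$
for every $p\in\Si_{\ell}$.

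Suppose $\ell=\{y_p=0\}$. Since $d(x_py_p)=x_p\,dy_p$ along~$\ell$, the equation of $\cL_{\ell}$ is now
$$x_py_p=t_p^++c+x_p\delta\qquad\hbox{for some}\quad c\in J,~~\delta\in\O_{S,p}\otimes J.$$
Replace $t_p^+$ by $t_p^++c$ and $y_p$ by $y_p-\delta$. This does not change the divisor
$\{x_py_p=t_p^-\}$ at the generic point of $\{x_p=0\}$, because $x_p\delta$ vanishes on that line
and $\m J=0$. The lines of $X_-$ are treated in the same way, by changing $t_p^-$ and~$x_p$.
\end{pf}

\begin{lmm}
\label{alllines_lmm}
A homomorphism $B\lra A$ to an Artinian algebra kills all $t_p^{\pm}$ if and only if
every line $\ell\subset X$ deforms to a line $\ell_A\subset S_A$.
In this case, $\cL_{\ell}$ is the restriction of $\ell_A$, and the two lines through each node
continue to meet. Furthermore, $B/(t_p^{\pm})_{p\in\Si}\sim\wh\O_{Z,z}$.
\end{lmm}

\begin{pf}
If all $t_p^{\pm}$ vanish, $\cL_{\ell}$ extends across each $p\in\Si_{\ell}$ as a coordinate axis.
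The two axes at a node meet along $x_p=y_p=0$.
For the converse, suppose the lines $\ell_A$ exist. By induction on the length of $A$, we may assume
that $\cL_{\ell}$ agrees with $\ell_A$ and that the $t_p^{\pm}$ vanish modulo an ideal $J\cong\kk$.
Then $\cL_{\ell}$ and $\ell_A$ differ by a section of $\cN_{\ell/S}(\Si_{\ell})\otimes J$, whose polar
part at $p$ has coefficient~$t_p^{\pm}$. This section is zero by~\eqref{acyclic_e}.

Thus, $B/(t_p^{\pm})$ classifies incidence-preserving deformations of $X$ together with a deformation
of $S$ containing them. As in the proof of Lemma~\ref{flag_lmm}, the first surjection
in~\eqref{surj_e} shows that it is smooth over the incidence algebra. It remains to apply~($I1$).
\end{pf}

\begin{lmm}
\label{NLideal_lmm}
The ideal $I_L$ equals $\fb=\big(t_p^++t_p^-,\;t_p^+t_p^-\big)_{p\in\Si}$.
\end{lmm}

\begin{pf}
Let $\cM$ be the line bundle on $U_j$ defined by the divisor
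$\sum_{\ell\subset X_+}\cL_{\ell}-\sum_{\ell\subset X_-}\cL_{\ell}$.
The punctured spectrum $U_p$ of $\O_{S_j,p}$ is covered by $\{x_p\neq0\}$ and $\{y_p\neq0\}$.
If $p$ is a node, the divisor is given on these two sets by $y_p-t_p^+/x_p$ and
$(x_p-t_p^-/y_p)^{-1}$. If $p$ is not a node, one of these functions is replaced by~$1$.
In both cases, up to a coboundary, the transition function of $\cM|_{U_p}$ is
\begin{equation}\label{cocycle_e}
c_p=\Big(1-\frac{t_p^+}{x_py_p}\Big)\Big(1-\frac{t_p^-}{x_py_p}\Big)
=1-\frac{t_p^++t_p^-}{x_py_p}+\frac{t_p^+t_p^-}{(x_py_p)^2}.
\end{equation}
Modulo $\fb$ we have $c_p=1$, so $\cM$ extends across~$\Si$.
The extension restricts to $L$ on $U$ and hence on~$S$. This proves $I_L\subset\fb$.

Next, we claim that the images in $H^2(S,\O_S)$ of the local cohomology classes
\begin{equation}\label{classes_e}
\big[(x_py_p)^{-1}\big]\in H^2_p(\O_S),~~p\in\Si,\qquad\hbox{and}\qquad
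\big[(x_py_p)^{-2}\big]\in H^2_p(\O_S),~~p\in E,
\end{equation}
are linearly independent. They pair with a form $f\,dx_p\wedge dy_p$ in $H^0(S,K_S)=H^0(\P^3,\O(s-4))$
to give the constant term and the $x_py_p$-coefficient of~$f$, respectively.
Each line carries $s-3$ points of $\Si$, including its nodes, so the values at $\Si$ of a section of
$\O_X(s-4)$ are arbitrary. By the first surjection in~\eqref{surj_e}, so are the constant terms.
A form vanishing on $X$ has zero constant terms, and by the second surjection its
$x_py_p$-coefficients at the nodes are arbitrary. The claim follows.

Let $A=B/(I_L+\m\fb+\m^j)$ and $J=\fb A$, so that $\m J=0$. The bundle $L$ extends to a bundle
$\cM'$ on~$S_A$. By uniqueness of extensions, $\cM$ and $\cM'$ are isomorphic over $U$ modulo~$J$.
They thus differ by a class in $H^1(U,\O_S)\otimes J$. Its image in
$H^1(U_p,\O_S)\otimes J=H^2_p(\O_S)\otimes J$ is $[c_p-1]$.
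Indeed, $\cM'$ is trivial on $U_p$, and this group injects into the Picard group of $U_p$ over $A$,
because units on $U_p$ extend across $p$ and so lift. By the exact sequence
$$H^1(U,\O_S)\lra\bigoplus_{p\in\Si}H^2_p(\O_S)\lra H^2(S,\O_S),$$
the classes $[c_p-1]$ add up to zero in $H^2(S,\O_S)\otimes J$.
By~\eqref{cocycle_e} and the independence of~\eqref{classes_e}, $J=0$.
Since $j$ is arbitrary, $\fb\subset I_L+\m\fb$. Nakayama's lemma gives $\fb=I_L$.
\end{pf}

\subsection{First-Order Structure}
\label{firstorder_subs}

We now prove Proposition~\ref{surface_prp}, with $F$ general,
$$P=B\big/(t_p^++t_p^-)_{p\in\Si},\qquad t_p=t_p^+,\qquad\hbox{and}\qquad I=(t_p)_{p\in E}\subset P.$$
By Lemmas~\ref{alllines_lmm} and~\ref{NLideal_lmm}, $P/I\sim\wh\O_{Z,z}$ and
$A(S,L)=P/(t_p^2)_{p\in E}$. It remains to show that $P$ is a power series ring and that
no nontrivial sign change preserves $W(P,I)\subset\kk^E$.

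Let $\cV$ be the space of tuples $\nu=(\nu_{\ell})_{\ell\subset X}$, where $\nu_{\ell}$ is a section of
$\cN_{\ell/\P^3}(\Si_{\ell})$ whose polar parts are tangent to~$S$.
Via $dF$, the sheaf of such sections is an extension of $\O_{\ell}(s)$ by $\cN_{\ell/S}(\Si_{\ell})$.
By~\eqref{acyclic_e},
\begin{equation}\label{dF_e}
dF:\cV\lra\bigoplus_{\ell\subset X}H^0\big(\ell,\O(s)\big)
\end{equation}
is an isomorphism. For $p\in\Si$, let $r_p^+(\nu)$ and $r_p^-(\nu)$ be the coefficients of
$x_p^{-1}\partial/\partial y_p$ and $y_p^{-1}\partial/\partial x_p$ in the polar parts of $\nu$ on the lines
of $X_+$ and $X_-$ through~$p$. If there is no such line, the coefficient is taken to be zero.
Since $H^1(\ell,\cN_{\ell/\P^3})=0$, the polar parts can be prescribed freely.
The tuples without poles form the space~$T$. Define $\rho:\cV\lra\kk^E$ by
$$\rho_p(\nu)=\al_p^{-1}\big(dF(\nu_{\ell_+})(p)-dF(\nu_{\ell_-})(p)\big),$$
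where $\ell_{\pm}\subset X_{\pm}$ are the lines through~$p$.
If $\nu$ has no pole at $p$, then
\begin{equation}\label{rhoreg_e}
\rho_p(\nu)=dz\big(\nu_{\ell_+}(p)\big)-dz\big(\nu_{\ell_-}(p)\big).
\end{equation}
Thus, after rescaling the equations $g_p$ independently of $F$, we have $\rho|_T=dg$.

Suppose $B\lra A$ is a homomorphism to an Artinian algebra which takes all $t_p^{\pm}$ into
an ideal $J\cong\kk$. Over $A/J$ the lines deform, by Lemma~\ref{alllines_lmm}.
Lift them arbitrarily to lines $\ell'\subset\P^3_A$.
Then $\cL_{\ell}$ differs from $\ell'$ by a normal field~$\nu_{\ell}$ on $\ell-\Si_{\ell}$.
By Lemma~\ref{normalform_lmm}, and because the equation $F_A$ of $S_A$ vanishes on $\cL_{\ell}$,
\begin{equation}\label{compare_e}
\nu\in\cV,\qquad r_p^{\pm}(\nu)=t_p^{\pm},\qquad dF(\nu_{\ell})=-F_A|_{\ell'}.
\end{equation}
If the two lifted lines at a node $p$ meet, evaluating $F_A$ at their common point gives $\rho_p(\nu)=0$.
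In particular, taking for $A$ the dual numbers over $\kk$ and for $\ell'$ the constant lifts, we obtain
a linear map from the tangent space of $B$ over $\La$ to $\ker\rho$, under which $r_p^{\pm}$ pulls back to
$dt_p^{\pm}$. This map is surjective by \eqref{dF_e} and~\eqref{surj_e}.

For $p\in E$, let $\nu^p\in\cV$ be equal to $x^{-1}\partial/\partial y$ on $\ell_+$, to
$-y^{-1}\partial/\partial x$ on $\ell_-$, and to zero on the other lines.
Let $M:\kk^E\lra\kk^E$ be the matrix with columns $\rho(\nu^p)$.
The subspace $\cV_0\subset\cV$ on which all $r_p^++r_p^-$ vanish consists of the tuples
\begin{equation}\label{V0_e}
\nu=\nu_0+\sum_{p\in E}w_p\nu^p,\qquad \nu_0\in T,\quad w_p=r_p^+(\nu),
\qquad\hbox{and}\qquad \rho(\nu)=dg(\nu_0)+Mw.
\end{equation}
By~\eqref{rhoreg_e}, the off-diagonal entries of $M$ do not depend on~$F$.
By~\eqref{alphabeta_e}, its diagonal entries are $2\be_p/\al_p$.
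By~\eqref{surj_e}, these form a general point of $\kk^E$ if $F$ is general.

Extend each relation $\eta_K$ by zero to a linear form on $\kk^E$, and let
$$W_1=dg(T)\subset W_2=\bigcap_K\ker\eta_K.$$
Call a matrix $M$ {\it good} if it is invertible and $M\ep M^{-1}W_1\not\subset W_2$
for every nontrivial sign change~$\ep$. This condition is open and invariant under scaling.
The identity matrix is good. For if $\ep W_1\subset W_2$, then $\eta_K\circ\ep$ is a relation among
the $dg_p$ at the nodes of~$K$. By~($I3$), $\ep$ is constant on these nodes, and by~($I4$) it is
constant on~$E$. It follows that a matrix with given off-diagonal entries and a general scalar diagonal
is good. Hence so is a matrix with these entries and a general diagonal.
We can therefore choose $F$ so that $M$ is good.

Since $M$ is invertible, $\rho(\cV_0)=\kk^E$, and so $\cV=\ker\rho+\cV_0$.
The forms $r_p^++r_p^-$, $p\in\Si$, are independent on $\cV$ and vanish on $\cV_0$.
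They are thus independent on $\ker\rho$. This means that the elements $t_p^++t_p^-$ of $B$ have independent
differentials, and $P$ is a power series ring.

Finally, we show that
\begin{equation}\label{sandwich_e}
M^{-1}W_1\subset W(P,I)\subset M^{-1}W_2.
\end{equation}
A tangent vector of $P$ restricts to an element of $W(P,I)$. The tangent vectors of $P$ map onto
$\cV_0\cap\ker\rho$, so by~\eqref{V0_e} the resulting elements fill out $M^{-1}W_1$.
For the second inclusion, let $w\in W(P,I)$ be nonzero, with kernel $I_w\subset I$.
For large $j$, the Artin-Rees lemma shows that the image $J$ of $I$ in $A=P/(I_w+\m^j)$ is identified
with $\kk$ by~$w$. Given a block~$K$, by~($I2$) we can choose the lifts $\ell'$ so that they meet at all
nodes of~$K$. The tuple $\nu$ of~\eqref{compare_e} then lies in $\cV_0$, satisfies $r_p^+(\nu)=w(t_p)$,
and $\rho(\nu)$ vanishes at the nodes of~$K$. Applying $\eta_K$ to~\eqref{V0_e} gives $\eta_K(Mw)=0$.

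If a sign change $\ep$ preserves $W(P,I)$, then $M\ep M^{-1}W_1\subset W_2$ by~\eqref{sandwich_e}.
Since $M$ is good, $\ep=\pm\id$. This completes the proof of Proposition~\ref{surface_prp}.

\section{Proof of Theorem~\ref{cone_thm}}
\label{tails_sec}

\subsection{Preliminaries}
\label{core_subs}

By Lemmas~\ref{flag_lmm} and~\ref{invariance_lmm}, the algebra $N$ of Theorem~\ref{cone_thm}
occurs over $A(S,L)$ for some smooth surface $S$ of degree $s\ge2$ and some line bundle~$L$.
Let $C\in|L(m)|$ be a smooth connected curve, with $m$ large.
Then $C$ spans $\P^3$, has genus at least~$2$, satisfies $H^1(S,\O_S(C))=0$, and the maps
\begin{equation}\label{normal_e}
H^0\big(\P^3,\O(a)\big)\lra H^0\big(C,\O(a)\big),\qquad 1\le a\le\max(s,a_0),
\end{equation}
are surjective. We view $\P^3$ as a linear subspace of~$\Pn$.
As in the proof of Lemma~\ref{flag_lmm}, \eqref{normal_e} implies that every equation of $C$
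of degree $1$ or $s$ extends to every deformation of $C$ in~$\Pn$.
In particular, each such deformation lies in a unique deformation of~$\P^3$, and
\begin{equation}\label{core_e}
\wh\O_{\Hilb(\Pn),C}\sim\wh\O_{\Hilb(\P^3),C}\sim A(S,L).
\end{equation}
Let $V=H^1(C,\cN_{C/\Pn})$, and let $V_S\subset V$ be the image of $H^1(C,\cN_{C/S})$. Then
$$V/V_S=H^1\big(C,\cN_{S/\Pn}|_C\big)=H^1\big(C,\O(s)\big)\oplus H^1\big(C,\O(1)\big)^{\oplus(n-3)}.$$
We put $r=\dim(V/V_S)+1$. Since $\cN_{C/S}=\O_C(C)$ and $H^1(S,\O_S(C))=0$, we have
$\dim V_S\le h^2(S,\O_S)$. The genus of $C$ grows quadratically in $m$ and its degree linearly,
so $h^1(C,\O(s))$ tends to infinity. We may thus assume that
\begin{equation}\label{rlarge_e}
r\ge2,\qquad r\ge\dim V_S,\qquad\hbox{and}\qquad r\ge h^1\big(C,\O(1)\big)~~\hbox{if}~n\ge4.
\end{equation}
If $z$ is a local coordinate at $p\in C$ and $\xi$ is an element of the fiber at $p$ of a vector bundle on $C$,
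we denote by $[\xi/z]$ the class in $H^1$ of the polar part~$\xi/z$.
By Serre duality, these classes span $H^1$ as $p$ runs over any dense open subset of~$C$.
For $\xi\in T_p\Pn$, let $u(p,\xi)\in V$ be the class $[\xi/z]$; the coordinate $z$ is understood.
These vectors span~$V$, and those with $\xi\in T_pS$ span~$V_S$.

\subsection{Local Equations}
\label{equations_subs}

Fix a hyperplane $\Pi\subset\Pn$ transverse to $C$ and coordinates $\vph=(\vph_1,\ldots,\vph_n)$
on $\Pn-\Pi$. Suppose $\Ga\subset\Pn_{\kk}$ is a stable curve which meets $\Pi$ transversally at
smooth points, and $D=\Ga\cap\Pi$. A deformation of $\Ga$ in $\Pn$ is the same thing as a deformation
of the pointed curve $(\Ga,D)$ together with lifts of the $n$ sections $\vph_i\in H^0(\Ga,\O(D))$.

Let $\D_{\Ga}$ be the universal deformation ring of $(\Ga,D)$; it is a power series ring.
For each $a\ge1$, there is a homomorphism of finite free $\D_{\Ga}$-modules
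$$\Phi_{\Ga}^a:K_{\Ga}^a\lra K_{\Ga}'^a,\qquad \Phi_{\Ga}^a\equiv0\pmod{\m},$$
whose kernel and cokernel are $H^0$ and $H^1$ of $\O(aD)$ after every base change; see \cite[\S5]{Mu}.
It is unique up to isomorphism. We omit the superscript if $a=1$.
Let $Q_{\Ga}$ be the completed local ring of the total space of $K_{\Ga}^{\oplus n}$ at the point $\vph|_{\Ga}$,
and denote the tautological element of $K_{\Ga}^{\oplus n}\otimes Q_{\Ga}$ by $\vph$ again.
Then $Q_{\Ga}$ is a power series ring and
\begin{equation}\label{model_e}
\wh\O_{\Hilb(\Pn),\Ga}=Q_{\Ga}\big/\big(\Phi_{\Ga}(\vph)\big).
\end{equation}

We first take $\Ga=C$. The element $G=\Phi_C(\vph)$ lies in a free $Q_C$-module with fiber
$\sH=H^1(C,\O(D))^{\oplus n}$. Since $T\Pn(-\log\Pi)=\O(\Pi)^{\oplus n}$, there is an exact sequence
$$0\lra TC(-D)\stackrel{d\vph}{\lra}\O_C(D)^{\oplus n}\lra\cN_{C/\Pn}\lra0.$$
Let $\sH''$ be the kernel of the resulting surjection $\sH\lra V$, and choose splittings
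$$\sH=\sH''\oplus V=\sH''\oplus V_S\oplus V'$$
and bases of the three summands.

\begin{lmm}
\label{core_lmm}
We can write $Q_C=P_C[[v]]$, with $P_C$ a power series ring and $v$ a tuple of $\dim\sH''$ variables,
and lift the basis of $\sH$ to a basis of $K_C'^{\oplus n}\otimes Q_C$, so that
$$G=(v,G_0,0),$$
where the entries of $G_0$ lie in the maximal ideal of~$P_C$.
\end{lmm}

\begin{pf}
Write $G=\sum f_je_j$, where the $f_j$ are minimal generators of the ideal $I$ generated by the entries of~$G$.
The reductions $\bar{e}_j\in\sH$ are then linearly independent.
Fix $j$ and choose an Artinian quotient $A$ of $Q_C$ in which $I$ maps onto an ideal $J\cong\kk$,
$f_j$ maps to a generator of~$J$, and the other $f_i$ map to zero.
Then $\bar{e}_j$ is the obstruction to lifting the sections $\vph$ from $A/J$ to~$A$.
It is the \v{C}ech class of the differences $\vph^{\al}-\vph^{\be}$ of local lifts.

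Let $F'$ be one of the $n-2$ equations of $S$ in $\Pn$, of degree $a\in\{1,s\}$.
It extends to an equation of the curve over $A/J$, which we lift to a polynomial $F'_A$ over~$A$.
Then $F'_A(\vph^{\al})$ is a $0$-cochain with values in $\O_C(aD)\otimes J$, and its coboundary is
$dF'(\vph^{\al}-\vph^{\be})$. Thus, $\bar{e}_j$ maps to zero in $V/V_S$.
The $e_j$ therefore lie in a direct summand with fiber $\sH''\oplus V_S$.
Lifting the basis of $\sH''\oplus V_S$ inside this summand, we obtain $G=(v,G_1,0)$ for some $v$ and~$G_1$.

The differential of $G$ vanishes along the fibers of $K_C^{\oplus n}$. On the tangent space
$H^1(C,TC(-D))$ of $\D_C$ it is induced by $d\vph$, up to sign. Its image is thus~$\sH''$.
It follows that the entries of $v$ are part of a system of variables, $Q_C=P_C[[v]]$, and that
$G_1=G_0+\Psi v$ with $G_0$ defined over $P_C$ and $\Psi\equiv0$ modulo~$\m$.
A change of basis which is the identity modulo $\m$ removes the term~$\Psi v$.
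\end{pf}

Next suppose that $\wh{C}=C\cup T_1\cup\ldots\cup T_r\subset\Pn$ is a stable curve transverse to~$\Pi$,
where the {\it tails} $T_i$ are disjoint smooth curves, $T_i$ meets $C$ at a single node~$p_i$, and
\begin{equation}\label{tail_e}
H^1\big(T_i,\O(1)(-2p_i)\big)=0.
\end{equation}
Let $z_i$ and $z_i'$ be local coordinates at $p_i$ on $C$ and on~$T_i$.
If $\psi$ is a function on $\wh{C}$ near $p_i$, let $\partial_i\psi$ be the derivative of $\psi|_{T_i}$ at
$p_i$ with respect to~$z_i'$.

\begin{lmm}
\label{tails_lmm}
We can write $\D_{\wh{C}}=\D_C[[y,\ze_1,\ldots,\ze_r]]$, where $\ze_i$ is the smoothing parameter of $p_i$
and $y$ is a tuple of further variables, so that for each $a\ge1$
$$K_{\wh{C}}^a=K_C^a\oplus\bigoplus_{i=1}^rK_i^a,\qquad K_{\wh{C}}'^a=K_C'^a,\qquad
\Phi_{\wh{C}}^a=(\Phi_C^a,0)+\sum_{i=1}^r\ze_i\Phi_i^a,$$
with all modules taken over $\D_{\wh{C}}$. The fiber of $K_i^a$ is $H^0(T_i,\O(aD-p_i))$, and $\partial_i$ does
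not vanish on it. The reduction of $\Phi_i^a$ modulo $\m$ is the map
$$H^0\big(\wh{C},\O(aD)\big)\lra H^1\big(C,\O(aD)\big),\qquad \psi\longmapsto\partial_i\psi\cdot[1/z_i].$$
\end{lmm}

\begin{pf}
Modulo the $\ze_i$, the universal curve is glued from deformations of $C$ and of the tails, and
there is an exact sequence
$$0\lra\bigoplus_i\O_{T_i}(aD-p_i)\lra\O_{\wh{C}}(aD)\lra\O_C(aD)\lra0.$$
By~\eqref{tail_e}, the terms on the left have no $H^1$, their $H^0$ is free, and $\partial_i$ does not
vanish on its fiber. The corresponding triangle of complexes splits, because a complex of free modules in
degrees $0$ and $1$ has no nonzero maps to a module in degree~$-1$.
Thus, $\Phi_{\wh{C}}^a$ is isomorphic to $(\Phi_C^a,0)$ modulo the~$\ze_i$.
Lifting bases gives the displayed formulas.

We can choose the variables so that $\partial/\partial\ze_i$ is the first-order deformation which is given by
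$z_iz_i'=\ze_i$ in the formal neighborhood of $p_i$ and is trivial elsewhere.
Near $p_i$, write $\psi=\psi_1(z_i)+\psi_2(z_i')$ and lift it by the same formula.
Modulo $\ze_i^2$, this lift differs from the trivial one by $\ze_i\,\partial_i\psi/z_i$ on the branch in~$C$.
Since restriction to $C$ is an isomorphism on $H^1$, the obstruction to lifting $\psi$ is
$\partial_i\psi\cdot[1/z_i]$, with the appropriate sign convention for $[\,\cdot\,]$.
\end{pf}

\subsection{Choice of the Tails}
\label{choice_subs}

By \eqref{core_e}, \eqref{model_e}, and Lemma~\ref{core_lmm}, $P_C/(G_0)\sim A(S,L)$.
The entries of $G_0$ are indexed by the basis of~$V_S$.
By Lemma~\ref{invariance_lmm}, there exists $w\in V_S$ such that
\begin{equation}\label{wchoice_e}
N(G_0;w)\sim N.
\end{equation}

\begin{lmm}
\label{choice_lmm}
There exist distinct points $p_1,\ldots,p_r\in C-\Pi$ and vectors $\xi_i\in T_{p_i}\Pn$ such that\\
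${}\quad$ (i) any $r-1$ of the vectors $u(p_i,\xi_i)$ form a basis of $V/V_S$;\\
${}\quad$ (ii) the vectors $u(p_i,\xi)$ with $1\le i\le r$ and $\xi\in T_{p_i}S$ span $V_S$;\\
${}\quad$ (iii) $\sum_iu(p_i,\xi_i)=-w$;\\
${}\quad$ (iv) if $n\ge4$ and $1\le a\le a_0$, the classes $[1/z_i]$ span $H^1(C,\O(aD))$.
\end{lmm}

\begin{pf}
If an irreducible family of vectors spans a space of dimension~$j$, then $j$ general members
of the family form a basis. By~\eqref{rlarge_e}, a general choice therefore satisfies (i), (ii), and~(iv).
By~(i), there is a relation $\sum c_iu(p_i,\xi_i)\in V_S$ with all $c_i\neq0$.
Replace $\xi_i$ by $c_i\xi_i$. By~(ii), we can then add vectors tangent to $S$ to the $\xi_i$ so that (iii) holds.
Neither change affects (i), (ii), or~(iv).
\end{pf}

By~(i), $\xi_i$ is not tangent to $S$, and hence not to~$C$.
By Halphen's theorem \cite[IV.6.1, IV.6.2]{Ha}, for all $g'\ge2$ and $d'\ge g'+3$ there is a smooth curve
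of genus $g'$ and degree $d'$ in $\P^3\subset\Pn$ with $H^1(\O(1))=0$.
Since $\O(1)$ is very ample on it, \eqref{tail_e} holds at each of its points.
Move such a curve so that it passes through $p_i$ and is tangent there to the line $\ell_i$ with direction~$\xi_i$.
The group of projective transformations preserving $p_i$ and $\ell_i$ acts transitively on $\Pn-\ell_i$,
on $\ell_i-p_i$, and on the hyperplanes missing~$p_i$.
Since $n\ge3$, a general translate $T_i$ is transverse to $\Pi$, meets $C$ only at~$p_i$, and misses the tails
chosen earlier. We scale $z_i'$ so that $\partial_i\vph=\xi_i$.

We take $T_1,\ldots,T_{r-1}$ of genus $2$ and degree~$5$. Let $g_1$ and $d_1$ be the genus and the degree of
their union with~$C$, and
$$g_0=\max\big(g_1+2,\;d_1-g_1+4\big).$$
If $g\ge g_0$ and $d\ge2g-1$, we can take $T_r$ of genus $g-g_1$ and degree $d-d_1$.
The resulting curve $\wh{C}$ is stable, of genus $g$ and degree~$d$.

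\subsection{Structure of the Main Component}
\label{structure_subs}

By Lemma~\ref{tails_lmm}, $Q_{\wh{C}}=P_C[[v,y,e,\ze]]$, where $e$ is a tuple of coordinates on
$\bigoplus_iK_i^{\oplus n}$. By Lemmas~\ref{core_lmm} and~\ref{tails_lmm}, the equations~\eqref{model_e} for
$\wh{C}$ are
\begin{equation}\label{three_e}
v+\sum_i\ze_i\be_i''=0,\qquad G_0+\sum_i\ze_i\be_i^S=0,\qquad \sum_i\ze_i\be_i'=0,
\end{equation}
where $\be_i''$, $\be_i^S$, and $\be_i'$ are the components of $\Phi_i(\vph)$ along $\sH''$, $V_S$, and~$V'$.
Consider the quotient $\kk[[e]]$ of $Q_{\wh{C}}$, over which only the embeddings of the tails vary.
By Lemma~\ref{tails_lmm}, over this quotient
\begin{equation}\label{beta_e}
(\be_i^S,\be_i')=u\big(p_i,\xi_i+b_i(e)\big),
\end{equation}
where $e\mapsto(b_1(e),\ldots,b_r(e))$ is a linear surjection onto $\bigoplus_iT_{p_i}\Pn$.

By (i) and~(iii) of Lemma~\ref{choice_lmm}, $\be_2',\ldots,\be_r'$ form a basis over $Q_{\wh{C}}$ and
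$$\be_1'+\sum_{i\ge2}\la_i\be_i'=0\qquad\hbox{with}\quad\la_i\equiv1\pmod{\m}.$$
Put $\tau=\ze_1$ and $\la_1=1$. The third equation in~\eqref{three_e} is equivalent to
\begin{equation}\label{tie_e}
\ze_i=\la_i\tau,\qquad i=2,\ldots,r.
\end{equation}
By the implicit function theorem, \eqref{tie_e} and the first equation in~\eqref{three_e} eliminate the
variables $\ze_2,\ldots,\ze_r$ and~$v$, all of which become divisible by~$\tau$.
We are left with the ring $P_C[[y,e,\tau]]$ and the equation
$$G_0=\tau\Upsilon,\qquad\hbox{where}\quad\Upsilon=-\sum_i\la_i\be_i^S.$$
Restrict $\Upsilon$ to the linear subspace of the $e$-variables on which $b_i(e)\in T_{p_i}S$ for all~$i$.
By~\eqref{beta_e}, the $\be_i'$ are constant there. Hence $\la_i=1$, and by~(iii)
$$\Upsilon=w-\sum_iu\big(p_i,b_i(e)\big).$$
By~(ii), the derivative of $\Upsilon$ with respect to $e$ is onto~$V_S$.
We can thus use the entries of $u=\Upsilon-\ti{w}$ in place of some of the variables~$e$. We conclude that
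\begin{equation}\label{final_e}
\wh\O_{\Hilb(\Pn),\wh{C}}\cong P_C[[\tau,u,y']]\big/\big(G_0-\tau(\ti{w}+u)\big)
\end{equation}
for some tuple of variables~$y'$.

Near $\wh{C}$, the open subscheme $\cH_{g,d}(\Pn)$ is the locus where $\ze_1\cdots\ze_r$ is invertible.
By~\eqref{tie_e}, this is the locus where $\tau$ is invertible.
Scheme-theoretic closure commutes with flat base change, so the completed local ring $A$ of
$\ov\cH_{g,d}^0(\Pn)$ at $\wh{C}$ is the quotient of~\eqref{final_e} by its $\tau$-power torsion.
By \eqref{Ndfn_e} and~\eqref{wchoice_e},
$$A\cong N(G_0;w)[[y']]\sim N.$$
In particular, this quotient is nonzero, and $\wh{C}$ does lie on the main component.
Together with~\eqref{tie_e}, this proves properties (1) and~(2).

Suppose now that $n\ge4$ and $1\le a\le a_0$. Over $A/(\tau)$ all nodes persist, and $C$ deforms as a subscheme
of~$\Pn$. By~\eqref{normal_e}, all sections of $\O_C(aD)$ extend to this deformation, so
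$\Phi_C^a\equiv0$ modulo~$\tau$. By Lemma~\ref{tails_lmm} and~\eqref{tie_e}, over $A$ we then have
$\Phi_{\wh{C}}^a=\tau\Phi'$, where $\Phi'$ agrees with $\sum_j\la_j\Phi_j^a$ on each~$K_i^a$.
The image of the reduction of $\Phi'$ thus contains all the classes $[1/z_i]$.
By (iv) of Lemma~\ref{choice_lmm}, $\Phi'$ is surjective. Therefore,
$$\pi_*\O(a)=\ker\Phi'\qquad\hbox{and}\qquad R^1\pi_*\O(a)=K_C'^a\otimes A/(\tau)$$
are free over $A$ and over $A/(\tau)$, respectively.
This proves~(3) and completes the proof of Theorem~\ref{cone_thm}.

\section{Proof of Theorem~\ref{main_thm} and Corollary~\ref{main_crl}}
\label{proof_sec}

Given $(Y,y)$, choose $(Z,z)$ as in Proposition~\ref{tougeron_prp}, and then $(S,L)$ and $(P,I)$ as in
Proposition~\ref{surface_prp}. By Lemma~\ref{invariance_lmm}, $\wh\O_{Y,y}$ occurs generically over $P/I$.
By Lemma~\ref{squares_lmm}, it occurs over $A(S,L)$.
By Lemmas~\ref{flag_lmm} and~\ref{invariance_lmm}, it occurs over $\wh\O_{\Hilb(\P^3),X}$ for a smooth curve
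$X\in|L(m)|$ with $m$ large. Theorem~\ref{main_thm} now follows from Theorem~\ref{cone_thm}.

For (1) of Corollary~\ref{main_crl}, take for $Y$ the union of two planes in $\bA^4_R$ meeting only along the origin.
For~(3), let $Y$ be a variety over~$\bF_p$. By Theorem~\ref{main_thm}, each closed point of $Y$ is in the image
of a scheme $U$ which is smooth over both $Y$ and a main component that has a resolution.
This resolution pulls back to a resolution of~$U$.

For~(2), take $Y=\textnormal{Spec}\,R[x]/(x^2-p)$ and $y=(x)$. We obtain a smooth morphism from a scheme $U$ to
the main component such that its image contains $\wh{C}$ and $p$ is a square on~$U$.
On a scheme smooth over~$R$, $p$ is not in the square of the maximal ideal at any point of characteristic~$p$.
Thus, if a stack smooth over $R$ maps to the main component, its fiber product with $U$ has no points of
characteristic~$p$, and its image misses~$\wh{C}$.
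Applying this to the locus of smooth curves, we see that the image of $U$, which is an open neighborhood of
$\wh{C}$ in the main component, contains no smooth curve of characteristic~$p$.
On the other hand, the smooth curves of characteristic~$0$ are dense in the main component.

\end{document}
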